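\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem*{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{Heat flow with torsion functions: The Lane--Emden conjecture under non-negative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Lane--Emden system has no positive solution below the critical hyperbola on any complete Riemannian manifold with non-negative Ricci curvature. The same holds for superlinear poly-harmonic systems and for the Hardy--Littlewood--Sobolev system of every real order $0<\gamma<n$. No growth, decay or integrability of the solution is assumed. This extends the Liouville theorem of Gidas and Spruck to systems, in its original geometric setting and with the sharp range of exponents. On the critical hyperbola, we show that a solution of finite energy can exist only if the manifold is Euclidean space. The main tool is a sharp inequality for the heat kernel and the torsion functions of two sets, which takes the place of the Pohozaev identity.
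\end{abstract}

{\small \noindent{\bf Keywords:}\, Lane--Emden conjecture; Hardy--Littlewood--Sobolev system; Poly-harmonic systems; Ricci curvature; Li--Yau inequality; Torsion function.\\
\noindent{\bf Mathematics Subject Classification:}\, 35B53; 35B33; 35J48; 45G15; 58J35.}

\section{Introduction}

This paper finds the sharp range of exponents for the Liouville property of Lane--Emden type systems on complete $n$-dimensional manifolds $M$ with non-negative Ricci curvature. We consider the poly-harmonic system
\begin{equation}\label{PDE}
\left\{\begin{array}{lll}
(-\Delta)^{k}u=v^{q}, & u>0, & \text{in } M,\\
(-\Delta)^{k}v=u^{p}, & v>0, & \text{in } M,
\end{array}\right.
\end{equation}
which is the Lane--Emden system when $k=1$, and the Hardy--Littlewood--Sobolev (HLS) system
\begin{equation}\label{HLS}
\left\{\begin{array}{lll}
u=I_\gamma(v^{q}), & u>0, & \text{in } M,\\
v=I_\gamma(u^{p}), & v>0, & \text{in } M.
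\end{array}\right.
\end{equation}
Here $p,q>0$, $0<\gamma<n$, and the Riesz potential $I_\gamma=(-\Delta)^{-\gamma/2}$ is defined through the heat semigroup $P_\tau=e^{\tau\Delta}$ by
\[
I_\gamma f=\frac{1}{\Gamma(\gamma/2)}\int_0^\infty \tau^{\gamma/2-1}P_\tau f\,d\tau .
\]
In $\R^n$ it is convolution with a multiple of $|x|^{\gamma-n}$. With $\gamma=2k$ in the case of \eqref{PDE}, the exponents are called {\bf subcritical} if
\begin{equation}\label{sub}
\frac{1}{1+p}+\frac{1}{1+q}>\frac{n-\gamma}{n},
\end{equation}
{\bf critical} if equality holds, and {\bf supercritical} otherwise.

We first recall the situation in $\R^n$. In the critical case, Lieb's extremals for the HLS inequality \cite{Lieb} solve \eqref{HLS}. Villavert \cite{V} combined the shooting method, degree theory and a Pohozaev identity on balls to solve \eqref{PDE}, and weighted versions of it, for all critical and supercritical exponents. The complementary statement, that there are no solutions in the subcritical case, is the Lane--Emden conjecture. For $k=1$ it was proved for radial solutions in \cite{Mitidieri}, for $n\le4$ in \cite{SZ,PQS,Souplet}, and in higher dimensions for parts of the subcritical region (cf.\ \cite{LLW} and the references therein). A proof in all dimensions, including weights, was given in a preprint of OpenAI \cite{OpenAI} in September 2026. Fractional and poly-harmonic versions followed in \cite{MW,LLZ,Le}, and the critical case is treated in \cite{GHPY}.

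The conjecture is modelled on the theorem of Gidas and Spruck \cite{GS} for the equation $-\Delta u=u^p$. That theorem holds not only in $\R^n$ but on every complete manifold with $\Ric\ge0$. In this setting, the sharp results we know of concern single equations. Ma, Wu and Wu \cite{MWW} treated superharmonic solutions of the subcritical biharmonic equation. For the critical second-order equation, a solution satisfying a suitable energy or decay condition forces $M=\R^n$ (cf.\ \cite{CM,FMM}). These proofs use Obata type identities modelled on explicit, conformally invariant solutions. Such solutions are not available at a general point of the critical hyperbola, and for systems the approach has given partial results even in $\R^n$ (cf.\ \cite{LLW,LeeLiWei}). Pohozaev and virial identities and the method of moving planes, in turn, rely on the dilations or reflections of $\R^n$.

We prove that \eqref{HLS} has no solution in the whole subcritical range, for every order $\gamma$, on every complete manifold with $\Ric\ge0$. The Euclidean results are not used, so we also obtain another proof of the conjecture in $\R^n$. The idea is to write $u^p$ and $v^q$ as superpositions of indicator functions of superlevel sets, and to give each set its own substitute for a dilation: its boundary moves outward with speed $|\nabla w|$, where $w$ is its torsion function. We show that under this motion the interaction energy of any two sets grows at least at the Euclidean rate. This one-sided version of the Pohozaev identity has the sign needed below the critical hyperbola, and it is easy to localize.

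Some ingredients have precedents. The reduction of the conjecture to a scale-invariant local energy bound appears in \cite{CHL}. As we understand it, the Euclidean proof \cite{OpenAI} also evaluates potentials on the boundaries of superlevel sets, working with pairs of intervals on parallel lines, and we claim no originality for that idea. The computation in Lemma \ref{lemma1} is a variant of the semigroup arguments in \cite{BL,BGG}. The new point is the two-set inequality of Theorem \ref{theorem1}.

Section \ref{prelim} fixes notation and states the results. Section \ref{pothm1} proves the two-set inequality. Section \ref{rest} deduces the Liouville and rigidity theorems for \eqref{HLS} and then transfers them to \eqref{PDE}.

\section{Preliminaries and Main Results}\label{prelim}

Throughout, $M$ is a complete, connected Riemannian manifold without boundary, of dimension $n\ge2$, with $\Ric\ge0$. We may assume that $M$ is non-compact. Indeed, on a compact manifold $I_\gamma f\equiv\infty$ for $f>0$, and \eqref{PDE} is ruled out by integration.

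We write $|A|$ for the volume of a set and $V(x,r)$ for the volume of the ball $B(x,r)$. We fix $o\in M$ and put $B_r=B(o,r)$. The heat kernel is $H_\tau(x,y)$. Unless stated otherwise, the positive constants $c,C,N$ depend only on $n,\gamma,p,q$, and in particular not on $M$. We use the following standard facts (cf.\ \cite{SY} for (a), \cite{LY,SC} for (b) and (c), and \cite{BGL} for (d)).
\begin{enumerate}[(a)]
\item For $0<r\le R$ we have $V(x,R)\le CR^n$ and $cR/r\le V(x,R)/V(x,r)\le (R/r)^n$.
\item $P_\tau1=1$ and, with $d=d(x,y)$,
\[
H_\tau\ge\frac{e^{-Cd^2/\tau}}{C\,V(x,\sqrt\tau)},\qquad
H_\tau+\sqrt\tau\,\big(|\nabla_xH_\tau|+|\nabla_yH_\tau|\big)+\tau|\partial_\tau H_\tau|\le\frac{Ce^{-d^2/(C\tau)}}{V(x,\sqrt\tau)} .
\]
\item (Li--Yau.) If $f\ge0$ is bounded and $\omega=P_\tau f>0$, then $|\nabla\omega|^2/\omega\le\Delta\omega+\frac{n}{2\tau}\omega$. Moreover, $H_\tau(x,z)\le Ce^{d(x,y)^2/(4\tau)}H_{2\tau}(y,z)$.
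\item (Bakry--\'Emery.) $|\nabla P_\tau F|\le P_\tau|\nabla F|$ for Lipschitz $F$ with compact support.
\end{enumerate}

\begin{definition}
A {\bf regular set} is a non-empty bounded open set $A\subset M$ with smooth boundary, not necessarily connected. Its {\bf torsion function} $w_A$ solves $-\Delta w_A=1$ in $A$, $w_A=0$ on $\partial A$, and is extended by zero. We denote by $\mu_A$ the measure $|\nabla w_A|\,dS$ on $\partial A$.
\end{definition}

By Green's formula, for $\phi$ smooth near $\overline A$,
\begin{equation}\label{green}
\int\phi\,d\mu_A=\int_A\phi+\int_Aw_A\,\Delta\phi .
\end{equation}
Our first theorem is the substitute for the Pohozaev identity.

\begin{theorem}\label{theorem1}
Let $A$ and $D$ be regular sets.
\begin{enumerate}[(i)]
\item For every $\tau>0$,
\[
\cR_\tau(A,D):=\int_A\int_D\Big\{H_\tau(x,y)+\Big(w_A(x)+w_D(y)+\frac{2\tau}{n}\Big)\partial_\tau H_\tau(x,y)\Big\}\,dy\,dx\ge0 .
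\]
\item If $0<\gamma<n$ and $\int_AI_\gamma\one_D<\infty$, then
\[
\cR(A,D):=\int I_\gamma\one_D\,d\mu_A+\int I_\gamma\one_A\,d\mu_D-\frac{n+\gamma}{n}\int_AI_\gamma\one_D\ge0 .
\]
\item Suppose that $M$ is not isometric to $\R^n$, and let $\Lambda>0$. There is a constant $c_*=c_*(M,o,\gamma,\Lambda)>0$ such that $\cR(A,D)\ge c_*$ in (ii) whenever $B_1\subset A\cap D$ and $|A|,|D|\le\Lambda$.
\end{enumerate}
\end{theorem}

\begin{remark}
For concentric balls in $\R^n$, equality holds in (i) and (ii) by scaling. For $\gamma=2$ and $A=D$, part (ii) is the sharp bound $\int_Aw_A\le\frac{n-2}{2n}\int_AI_2\one_A$ for the torsional rigidity of a set in terms of its Newtonian energy.
\end{remark}

By a solution of \eqref{HLS} we mean a pair of positive continuous functions satisfying the equations at every point. The following is our main result.

\begin{theorem}\label{theorem2}
Let $0<\gamma<n$ and let $p,q>0$ be subcritical. Then \eqref{HLS} has no solution on $M$.
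\end{theorem}

\begin{theorem}\label{theorem3}
Let $0<\gamma<n$ and let $p,q>0$ be critical. If \eqref{HLS} has a solution with $u\in L^{p+1}(M)$, then $M$ is isometric to $\R^n$.
\end{theorem}

For the differential systems, these theorems give the following.

\begin{corollary}\label{corollary1}
Let $n\ge3$ and $p,q>0$. The Lane--Emden system $-\Delta u=v^q$, $-\Delta v=u^p$ has no positive classical solution on $M$ if
\[
\frac1{1+p}+\frac1{1+q}>\frac{n-2}{n}.
\]
\end{corollary}

\begin{corollary}\label{corollary2}
Let $k\in[1,n/2)$ be an integer and let $p,q>0$ with $pq>1$. System \eqref{PDE} has a classical solution on some complete $n$-dimensional manifold with $\Ric\ge0$ if and only if
\[
\frac1{1+p}+\frac1{1+q}\le\frac{n-2k}{n}.
\]
If equality holds and there is a solution on $M$ with $u\in L^{p+1}(M)$, then $M$ is isometric to $\R^n$.
\end{corollary}

\begin{remark}
The existence part of Corollary \ref{corollary2} is the known result in $\R^n$ (cf.\ \cite[Corollary 2]{V}). The condition $pq>1$ cannot be dropped, as $u=v=\cosh x_1$ shows for even $k$. We do not know whether the integrability assumption in Theorem \ref{theorem3} can be removed, and we do not treat weights.
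\end{remark}

\section{Proof of Theorem \ref{theorem1}}\label{pothm1}

We first prove a bilinear form of the Li--Yau inequality. We then apply it to a decomposition of $\one_A$ and $\one_D$ into layers, chosen so that the resulting terms add up exactly to a multiple of $\cR_\tau(A,D)$.

Fix $\tau>0$, set $\beta=2\tau/n$, and write
\[
\langle f,g\rangle=\iint f(x)g(y)H_\tau(x,y)\,dx\,dy,\qquad
[f,g]=\iint f(x)g(y)\,\partial_\tau H_\tau(x,y)\,dx\,dy .
\]
Call $(f,F,X)$ an {\bf admissible triple} if $f\ge0$ is bounded with compact support and $\int f>0$, the function $F$ is Lipschitz with compact support, $X$ is a bounded vector field, and $\nabla F=fX$ almost everywhere.

\begin{lemma}\label{lemma1}
Let $(f,F,X)$ and $(g,G,Y)$ be admissible triples. There are smooth vector fields $Z_s$, $0<s\le\tau$, such that
\begin{align}
&\langle f|X|^2,g\rangle+\langle f,g|Y|^2\rangle+\beta\langle f,g\rangle
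+2[F,G]+2\beta[F,g]+2\beta[f,G]+\beta^2[f,g]\notag\\
&\qquad\ge2\int_0^\tau\!\!\int_M(P_sf)(P_{\tau-s}g)\,\Big|\nabla Z_s+\frac1n\Id\Big|^2\,dx\,ds .\label{bilinear}
\end{align}
\end{lemma}

\begin{proof}
For $s>0$ put
\[
\omega=P_sf>0,\qquad h=P_sF+\frac{2s}{n}\,\omega,\qquad Z=\frac{\nabla h}{\omega},
\]
and define $\Theta=\Phi-|\nabla h|^2/\omega$, where
\[
\Phi=P_s(f|X|^2)+\frac{4s}{n}\Delta P_sF+\frac{4s^2}{n^2}\Delta\omega+\frac{2s}{n}\omega .
\]
Since $(\partial_s-\Delta)h=\frac2n\omega$, Bochner's formula gives
\[
(\partial_s-\Delta)\frac{|\nabla h|^2}{\omega}=-2\omega|\nabla Z|^2-2\omega\Ric(Z,Z)+\frac4nZ\cdot\nabla\omega .
\]
On the other hand,
\[
(\partial_s-\Delta)\Phi=\frac4n\Delta h+\frac2n\omega=\frac4n\,\omega\dv Z+\frac4nZ\cdot\nabla\omega+\frac2n\omega .
\]
Subtracting and using $\Ric\ge0$, we obtain
\begin{equation}\label{super}
(\partial_s-\Delta)\Theta\ge S:=2\omega\,\Big|\nabla Z+\frac1n\Id\Big|^2 .
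\end{equation}

Next we bound $\Theta$ from below. By (d) and the Cauchy--Schwarz inequality, $|\nabla P_sF|^2\le\omega P_s(f|X|^2)$ and $|\nabla P_sF|\le\|X\|_\infty\,\omega$. Expanding $|\nabla h|^2$ and using (c), we find
\[
\Theta\ge-\frac{4s}{n}\big(|\Delta P_sF|+\|X\|_\infty|\nabla\omega|\big)\ge-C\|f\|_\infty\|X\|_\infty\sqrt s .
\]
The last step uses (b) and $\Delta P_sF(x)=-\int\nabla_yH_s(x,y)\cdot\nabla F(y)\,dy$.

Thus $\Theta$ plus a constant is non-negative on $M\times(0,\tau]$. Compare this function with the solutions of the Dirichlet problems for $\partial_s-\Delta$ with source $S$ on an exhaustion of $M$. Since $P_s1=1$, we get
\[
\Theta(\cdot,\tau)\ge\inf_M\Theta(\cdot,\epsilon)+\int_\epsilon^\tau P_{\tau-s}S(\cdot,s)\,ds\qquad(0<\epsilon<\tau).
\]
Letting $\epsilon\to0$ shows that $\int g\,\Theta(\cdot,\tau)$ is at least the right side of \eqref{bilinear}.

Finally, at $s=\tau$ we have $g|\nabla h|^2/\omega\ge2\nabla h\cdot\nabla G-\omega g|Y|^2$. Integration by parts gives
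\[
-\int g\,\frac{|\nabla h|^2}{\omega}\le\langle f,g|Y|^2\rangle+2[F,G]+2\beta[f,G],
\]
while $\int g\,\Phi=\langle f|X|^2,g\rangle+2\beta[F,g]+\beta^2[f,g]+\beta\langle f,g\rangle$. Hence $\int g\,\Theta(\cdot,\tau)$ is at most the left side of \eqref{bilinear}.
\end{proof}

The next lemma says that sets of small volume have small torsion functions.

\begin{lemma}\label{lemma2}
There is a constant $c_0=c_0(n)>0$ such that $w_A(x)\le2\rho^2$ whenever $A$ is regular and $|A|\le c_0V(x,\rho)$. In particular,
\begin{equation}\label{torsion}
w_A\le CR^2\big(|A|/|B_R|\big)^{2/n}\quad\text{if }A\subset B_R .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{green}, $\Delta w_A=\mu_A-\one_A\ge-1$ in distributions, so $w_A\le s+P_sw_A$ for all $s>0$. Let $Q=\sup_yw_A(y)/(\rho+d(x,y))^2$, which is finite. Given $y$, put $r=\rho+d(x,y)$, so that $V(y,r)\ge V(x,\rho)$. Taking $s=r^2$ and using (b),
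\[
w_A(y)\le r^2+\frac{CQ}{V(x,\rho)}\int_Ae^{-d(y,z)^2/(Cr^2)}\big(r+d(y,z)\big)^2dz\le(1+Cc_0Q)\,r^2 .
\]
Hence $Q\le2$ if $c_0$ is small, which proves the first claim. For $x\in B_R$, (a) gives $V(x,\rho)\ge c\min\{(\rho/R)^n,\rho/R\}|B_R|$. So we may take $\rho=CR(|A|/|B_R|)^{1/n}$, and \eqref{torsion} follows.
\end{proof}

\begin{lemma}\label{lemma3}
If $M$ is not isometric to $\R^n$, there are a regular set $\Omega$ and a number $\kappa>0$ such that $\int_\Omega|\nabla Z+\frac1n\Id|^2\ge\kappa$ for every smooth vector field $Z$.
\end{lemma}

\begin{proof}
Suppose not, and exhaust $M$ by connected regular sets $\Omega_1\subset\Omega_2\subset\cdots$ containing $o$. By Rellich's theorem, the map $Z\mapsto\nabla Z$ from $H^1(\Omega_j)$ to $L^2(\Omega_j)$ has closed range. So $\nabla Z=-\frac1n\Id$ has a solution on each $\Omega_j$, and every such solution is smooth.

Two solutions differ by a parallel field, so a solution is determined by its value at $o$. As $j$ increases, the sets of these values form a decreasing sequence of non-empty affine subspaces of $T_oM$, which is eventually constant. Hence there is a solution on all of $M$. The Hessian of $n^2|Z|^2/2$ is then the metric. A complete manifold carrying such a function is isometric to $\R^n$ (cf.\ \cite{Tashiro}).
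\end{proof}

\begin{proof}[{\bf \underline{Proof of Theorem \ref{theorem1}}}]
(i) Let $\pi_i(t)=e^{-t}t^i/i!$, $i\ge0$, be the Poisson weights. They satisfy $\sum_i\pi_i=1$ and $\sum_ii\,\pi_i(t)=t$. Also, for any sequence $(\xi_i)$ of polynomial growth,
\begin{equation}\label{poisson}
\frac{d}{dt}\sum_i\xi_i\pi_i=\sum_i(\xi_{i+1}-\xi_i)\pi_i .
\end{equation}
For $\ell=0,1,2,\ldots$ define
\[
f_\ell=\pi_\ell(w_A/\beta)\,\one_A,\qquad F_\ell=\beta\sum_{i>\ell}f_i,\qquad K_\ell=\beta^2\sum_{i>\ell}(i-\ell-1)f_i .
\]
Define $g_\ell$, $G_\ell$, $\widetilde K_\ell$ in the same way from $D$.

Since $\pi_i(0)=0$ for $i\ge1$, the functions $F_\ell$ and $K_\ell$ vanish on $\partial A$ and are Lipschitz on $M$. By \eqref{poisson},
\[
\nabla F_\ell=f_\ell\nabla w_A,\qquad\nabla K_\ell=F_\ell\nabla w_A .
\]
Thus $(f_\ell,F_\ell,\nabla w_A)$ is admissible. The field $\nabla K_\ell$ also vanishes on $\partial A$, so $\Delta K_\ell=f_\ell|\nabla w_A|^2-F_\ell$ in distributions on $M$. Consequently,
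\[
\langle f_\ell|\nabla w_A|^2,g_\ell\rangle=\langle F_\ell,g_\ell\rangle+[K_\ell,g_\ell].
\]
The same statements hold for $D$. For the triples $(f_\ell,F_\ell,\nabla w_A)$ and $(g_\ell,G_\ell,\nabla w_D)$, the left side of \eqref{bilinear} therefore equals
\begin{align*}
T_\ell={}&\langle F_\ell,g_\ell\rangle+\langle f_\ell,G_\ell\rangle+\beta\langle f_\ell,g_\ell\rangle\\
&+[K_\ell,g_\ell]+[f_\ell,\widetilde K_\ell]+2[F_\ell,G_\ell]+2\beta[F_\ell,g_\ell]+2\beta[f_\ell,G_\ell]+\beta^2[f_\ell,g_\ell],
\end{align*}
and $T_\ell\ge0$ by Lemma \ref{lemma1}.

We now sum over $\ell$ and expand in the functions $f_i$ and $g_j$. All series converge absolutely because $w_A$ and $w_D$ are bounded. In the first line, each term $\beta\langle f_i,g_j\rangle$ occurs exactly once. In the second line, the coefficient of $\beta^2[f_i,g_j]$ is
\[
(|i-j|-1)+2\min\{i,j\}+2\quad\text{if }i\ne j,\qquad\quad 2i+1\quad\text{if }i=j .
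\]
In both cases it equals $i+j+1$. Since $\sum_if_i=\one_A$ and $\beta\sum_ii f_i=w_A$, and likewise for $D$, we conclude that
\begin{equation}\label{sum}
0\le\sum_{\ell\ge0}T_\ell=\beta\Big\{\langle\one_A,\one_D\rangle+[w_A,\one_D]+[\one_A,w_D]+\beta[\one_A,\one_D]\Big\}=\beta\,\cR_\tau(A,D).
\end{equation}

(ii) Let $e(\tau)=\int_AP_\tau\one_D$. By \eqref{green},
\[
\cR_\tau(A,D)=\int P_\tau\one_D\,d\mu_A+\int P_\tau\one_A\,d\mu_D-e(\tau)+\frac{2\tau}{n}e'(\tau).
\]
Multiply by $\tau^{\gamma/2-1}$, integrate in $\tau$, and integrate the last term by parts. The boundary term $\frac2n\tau^{\gamma/2}e(\tau)$ tends to zero as $\tau\to0$, since $e$ is bounded. It also tends to zero along a sequence $\tau\to\infty$, since $\int_0^\infty\tau^{\gamma/2-1}e\,d\tau<\infty$. Hence
\begin{equation}\label{subord}
\cR(A,D)=\frac1{\Gamma(\gamma/2)}\int_0^\infty\tau^{\gamma/2-1}\cR_\tau(A,D)\,d\tau\ge0 .
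\end{equation}

(iii) In this part the constants may depend on $M$, $o$ and $\Lambda$. Since $M$ has infinite volume, Lemma \ref{lemma2} gives $w_A,w_D\le C$ on $B_1$. Thus $f_0,g_0\ge c\one_{B_1}$ for $1\le\tau\le2$. With $\Omega$ and $\kappa$ from Lemma \ref{lemma3}, it follows that $(P_sf_0)(P_{\tau-s}g_0)\ge c$ on $\Omega$ for $\frac14\le s\le\frac12$. Lemma \ref{lemma1} now yields $T_0\ge c\kappa$ for $1\le\tau\le2$, and the claim follows from \eqref{sum} and \eqref{subord}.
\end{proof}

\section{The Remaining Proofs}\label{rest}

We use two standard tools. First, for $0<r<R$ and $\delta=R-r$, there is a {\bf cut-off for $(r,R)$}, that is, a function $\eta\in C_c^\infty(B_R)$ with
\[
0\le\eta\le1,\qquad\eta=1\text{ on }B_r,\qquad\delta|\nabla\eta|+\delta^2|\Delta\eta|\le C .
\]
By (b), one may take $\eta=\zeta(P_{c\delta^2}\one_{B_{r+\delta/2}})$, where $c$ is small and $\zeta:[0,1]\to[0,1]$ is smooth, equal to $0$ on $[0,\frac14]$ and to $1$ on $[\frac34,1]$.

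The second tool is the {\bf iteration lemma} \cite[Lemma 1.1]{GG}. Suppose that $E\ge0$ is bounded on $[r_0,R_0]$, that $0\le\vartheta<1$, and that $E(r)\le\vartheta E(R)+K(R-r)^{-N}$ for all $r_0\le r<R\le R_0$. Then $E(r_0)\le C(\vartheta,N)K(R_0-r_0)^{-N}$.

\subsection{A Local Pohozaev Type Inequality}

\begin{lemma}\label{lemma4}
Let $(u,v)$ solve \eqref{HLS}, and let $0<r<R$, $L>0$ and $0\le\varepsilon\le\frac12\min\{p,q\}$. Suppose that $w_A\le Lt^{-\varepsilon}$ whenever $t>0$ and $A$ is a regular subset of $B_R\cap\{u>t\}$ or of $B_R\cap\{v>t\}$. Then
\begin{align}
\mathcal G+\frac{n+\gamma}{n}\int_{B_r}u^pI_\gamma(v^q\one_{B_r})\le{}&\frac{p}{p+1}\int_{B_R}u^{p+1}+\frac{q}{q+1}\int_{B_R}v^{q+1}\notag\\
&+\frac{CL}{(R-r)^2}\int_{B_R\setminus B_r}\big(u^{p+1-\varepsilon}+v^{q+1-\varepsilon}\big)\label{local}
\end{align}
with $\mathcal G=0$. If, in addition, $M$ is not isometric to $\R^n$, $u\in L^{p+1}(M)$, $v\in L^{q+1}(M)$ and $r\ge1$, then \eqref{local} holds with a number $\mathcal G>0$ independent of $r,R,L,\varepsilon$.
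\end{lemma}

\begin{proof}
Let $\eta$ be a cut-off for $(r,R)$ and fix an integer $m\ge4/\min\{p,q\}$. On $\{\eta>0\}$ the function $\phi=\eta^{-m}\ge1$ satisfies
\[
|\Delta\phi|\le C(R-r)^{-2}\phi^{1+2/m}\,\one_{B_R\setminus B_r}.
\]
Let $1<\lambda<2$. Choose smooth functions $\hat u,\hat v$ with $u/\lambda\le\hat u\le u$ and $v/\lambda\le\hat v\le v$ on $B_R$, and set
\[
A_t=\{\eta^m\hat u>t\},\qquad D_s=\{\eta^m\hat v>s\}.
\]
By Sard's theorem, these sets are regular or empty for all $t$ and $s$ in an open set of full measure in $(0,\infty)$. Empty sets contribute zero below. We have
\[
\int_0^\infty\one_{A_t}\,d(t^p)=(\eta^m\hat u)^p\le u^p,\qquad\int_0^\infty\one_{D_s}\,d(s^q)=(\eta^m\hat v)^q\le v^q .
\]
Also $I_\gamma\one_{D_s}\le s^{-q}u$, so Theorem \ref{theorem1}(ii) applies to $(A_t,D_s)$. Integrating the definition of $\cR(A_t,D_s)$ and using \eqref{HLS}, we get
\begin{align}
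&\iint\cR(A_t,D_s)\,d(t^p)\,d(s^q)+\frac{n+\gamma}{n\lambda^{p+q}}\int_{B_r}u^pI_\gamma(v^q\one_{B_r})\notag\\
&\qquad\le\int_0^\infty\!\!\int u\,d\mu_{A_t}\,d(t^p)+\int_0^\infty\!\!\int v\,d\mu_{D_s}\,d(s^q).\label{layers}
\end{align}

On $\partial A_t$ we have $u\le\lambda\hat u=\lambda t\phi$. By \eqref{green}, the first term on the right of \eqref{layers} is therefore at most $\lambda$ times
\begin{align*}
&\int_0^\infty pt^p\int_{A_t}\big(\phi+Lt^{-\varepsilon}|\Delta\phi|\big)\,dx\,dt\\
&\qquad=\frac{p}{p+1}\int_{\{\eta>0\}}\phi\Big(\frac{\hat u}{\phi}\Big)^{p+1}
+\frac{pL}{p+1-\varepsilon}\int_{\{\eta>0\}}|\Delta\phi|\Big(\frac{\hat u}{\phi}\Big)^{p+1-\varepsilon}\\
&\qquad\le\frac{p}{p+1}\int_{B_R}u^{p+1}+\frac{CL}{(R-r)^2}\int_{B_R\setminus B_r}u^{p+1-\varepsilon}.
\end{align*}
Here we used $\phi\ge1$ and $1+2/m\le p+1-\varepsilon$. The second term is estimated in the same way. Since $\cR\ge0$, letting $\lambda\to1$ proves \eqref{local} with $\mathcal G=0$.

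Under the additional assumptions, fix $t_0>0$ with $u,v>4t_0$ on $B_1$. For $t,s\in[t_0,2t_0]$, the sets $A_t$ and $D_s$ contain $B_1$. Their volumes are at most $t_0^{-p-1}\int u^{p+1}$ and $t_0^{-q-1}\int v^{q+1}$, respectively. By Theorem \ref{theorem1}(iii), the first term in \eqref{layers} is then bounded below by a positive number independent of $r$, $R$ and $\lambda$.
\end{proof}

\subsection{Non-existence and Rigidity}

We need the usual estimates for supersolutions.

\begin{lemma}\label{lemma5}
Let $u,v$ be positive and continuous, with $u\ge I_\gamma(v^q)$ and $v\ge I_\gamma(u^p)$. Then $pq>1$ and
\begin{equation}\label{mass}
\int_{B_2}(u^p+v^q)\le C|B_1| .
\end{equation}
Moreover, for $1\le r<R\le2$,
\begin{equation}\label{tail}
I_\gamma(v^q\one_{M\setminus B_R})+I_\gamma(u^p\one_{M\setminus B_R})\le C(R-r)^{-n}\quad\text{on }B_r .
\end{equation}
\end{lemma}

\begin{proof}
Put $m_u(\rho)=\inf_{B_\rho}u$ and $m_v(\rho)=\inf_{B_\rho}v$. The lower bound in (b), used for $\rho^2\le\tau\le2\rho^2$, gives
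\[
m_u(\rho)\ge\frac{c\rho^\gamma}{|B_\rho|}\int_{B_\rho}v^q\ge c\rho^\gamma m_v(\rho)^q,\qquad
m_v(\rho)\ge\frac{c\rho^\gamma}{|B_\rho|}\int_{B_\rho}u^p\ge c\rho^\gamma m_u(\rho)^p .
\]
Hence $m_u(\rho)^{1-pq}\ge c\rho^{\gamma(1+q)}$ for all $\rho>0$. Since $m_u(\rho)\le u(o)$, this forces $pq>1$. Taking $\rho=2$, we obtain $m_u(2)\le C$, likewise $m_v(2)\le C$, and then \eqref{mass}.

For $x,x'\in B_2$, the Harnack inequality in (c) gives
\[
\int_1^\infty\tau^{\gamma/2-1}P_\tau(v^q)(x)\,d\tau\le C\int_1^\infty\tau^{\gamma/2-1}P_{2\tau}(v^q)(x')\,d\tau\le Cu(x').
\]
Taking the infimum over $x'$, we see that the left side is at most $C$. If $\tau\le1$ and $d=d(x,y)\ge\delta=R-r$, then (a) and (b) give
\[
H_\tau(x,y)\le\frac{C\delta^{-n}e^{-d^2/C}}{V(x,1)}\le C\delta^{-n}H_s(x,y)\qquad(s_0\le s\le2s_0)
\]
for a suitable $s_0=s_0(n)\ge1$. So for $x\in B_r$, the times $\tau\le1$ contribute at most $C\delta^{-n}$ to $I_\gamma(v^q\one_{M\setminus B_R})(x)$. The same argument applies to $u^p$, and \eqref{tail} follows.
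\end{proof}

When $pq>1$, define
\[
a=\frac{\gamma(q+1)}{pq-1},\qquad b=\frac{\gamma(p+1)}{pq-1}.
\]
If all distances on $M$ are divided by $R$, then $\Ric\ge0$ is preserved and $(R^au,R^bv)$ solves the same system on the rescaled manifold. This holds for both \eqref{HLS} and \eqref{PDE}.

\begin{proof}[{\bf \underline{Proof of Theorem \ref{theorem2}}}]
Assume that $(u,v)$ is a solution. Then $pq>1$ by Lemma \ref{lemma5}, and \eqref{sub} is equivalent to each of the inequalities
\begin{equation}\label{sub2}
\frac{p}{p+1}+\frac{q}{q+1}<\frac{n+\gamma}{n},\qquad\qquad a(p+1)>n .
\end{equation}
For $1\le r\le2$ set
\[
E(r)=\frac1{|B_1|}\max\Big\{\int_{B_r}u^{p+1},\ \int_{B_r}v^{q+1}\Big\}.
\]
Let $1\le r<R\le2$, $\delta=R-r$ and $\rho=(r+R)/2$. By \eqref{mass} and \eqref{tail},
\[
\int_{B_\rho}u^pI_\gamma(v^q\one_{B_\rho})\ge\int_{B_r}u^p\big(u-C\delta^{-n}\big)\ge\int_{B_r}u^{p+1}-C\delta^{-n}|B_1| .
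\]
The left side equals $\int_{B_\rho}v^qI_\gamma(u^p\one_{B_\rho})$, so the same lower bound holds with $v^{q+1}$ in place of $u^{p+1}$.

If $A\subset B_2\cap\{u>t\}$ is regular, then $|A|\le C\min\{1,t^{-p}\}|B_2|$ by \eqref{mass}. Hence $w_A\le C\min\{1,t^{-2p/n}\}$ by \eqref{torsion}, and similarly for $v$. So Lemma \ref{lemma4} applies to the radii $\rho<R$, with $\varepsilon=\min\{p,q\}/n$ and $L=C$. Estimating the last term of \eqref{local} by Young's inequality, we find that for every $\epsilon_0>0$,
\[
\frac{n+\gamma}{n}\,E(r)\le\Big(\frac{p}{p+1}+\frac{q}{q+1}+\epsilon_0\Big)E(R)+C(\epsilon_0)\,(R-r)^{-N}.
\]
By the first inequality in \eqref{sub2}, the iteration lemma applies when $\epsilon_0$ is small. It gives $E(1)\le C$.

This constant does not depend on the manifold or on the solution. Rescaling and using (a), we obtain
\[
\int_{B_R}u^{p+1}\le C|B_R|\,R^{-a(p+1)}\le CR^{\,n-a(p+1)}\qquad\text{for all }R>0 .
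\]
By the second inequality in \eqref{sub2}, the right side tends to zero as $R\to\infty$. This contradicts $u>0$.
\end{proof}

\begin{proof}[{\bf \underline{Proof of Theorem \ref{theorem3}}}]
By the symmetry of the heat kernel,
\[
E_\infty:=\int_Mu^{p+1}=\int_Mu^pI_\gamma(v^q)=\int_Mv^{q+1}<\infty .
\]
Suppose that $M$ is not isometric to $\R^n$. By \eqref{torsion}, we may apply Lemma \ref{lemma4} with $R=2r$, $\varepsilon=0$ and $L=Cr^2$. As $r\to\infty$, the last term of \eqref{local} tends to zero, and monotone convergence gives
\[
\mathcal G+\frac{n+\gamma}{n}E_\infty\le\Big(\frac{p}{p+1}+\frac{q}{q+1}\Big)E_\infty=\frac{n+\gamma}{n}E_\infty .
\]
This contradicts $\mathcal G>0$.
\end{proof}

\subsection{Proof of Corollaries \ref{corollary1} and \ref{corollary2}}

It remains to pass from \eqref{PDE} to \eqref{HLS}. This requires the super poly-harmonic property. In $\R^n$ that property is usually proved with spherical averages or explicit test functions. On $M$ we use the heat semigroup instead.

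\begin{lemma}\label{lemma6}
Let $k\in[1,n/2)$ be an integer and let $pq>1$. Every classical solution of \eqref{PDE} solves \eqref{HLS} with $\gamma=2k$.
\end{lemma}

\begin{proof}
By elliptic regularity, $u$ and $v$ are smooth. Put $u_j=(-\Delta)^ju$. In this proof all norms are taken with respect to $dx/|B_1|$, and $\|z\|_{(r)}$ denotes the norm of $L^1(B_r)$.

\medskip
\noindent{\bf Step 1: The intermediate Laplacians.} Let $\eta$ be a cut-off for $(r,R)$ and let $\delta=R-r$. For smooth $z$ and $T>0$,
\begin{equation}\label{duhamel}
\eta z=P_T(\eta z)-\int_0^TP_\tau\Delta(\eta z)\,d\tau,\qquad
\Delta(\eta z)=\eta\Delta z+2\dv(z\nabla\eta)-z\Delta\eta .
\end{equation}
By (b), we have $\|P_\tau\Delta(\eta z)\|_{L^1}\le C\tau^{-1}\|z\|_{(R)}$ and
\begin{equation}\label{comm}
\|P_\tau\Delta(\eta z)-P_\tau(\eta\Delta z)\|_{L^1}\le C\big(\tau^{-1/2}\delta^{-1}+\delta^{-2}\big)\|z\|_{(R)} .
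\end{equation}
Let $1\le j\le k-1$, $0<\epsilon<1$ and $T=\epsilon^2\delta^2$. These two bounds, with $z=u_{j-1}$, give $\|P_T(\eta u_j)\|_{L^1}\le CT^{-1}\|u_{j-1}\|_{(R)}$. Then \eqref{duhamel} and \eqref{comm}, with $z=u_j$, give
\[
\|u_j\|_{(r)}\le C\epsilon^{-2}\delta^{-2}\|u_{j-1}\|_{(R)}+C\epsilon\|u_j\|_{(R)}+\epsilon^2\delta^2\|u_{j+1}\|_{(R)} .
\]
Since $u_k=v^q>0$, testing with $\eta$ also gives $\|u_k\|_{(r)}\le C\delta^{-2}\|u_{k-1}\|_{(R)}$.

Fix $\rho>0$ and put $Q_j=\sup_{0<r<\rho}(\rho-r)^{2j}\|u_j\|_{(r)}<\infty$. Choosing $R=(r+\rho)/2$ above, we obtain
\[
Q_k\le CQ_{k-1},\qquad Q_j\le C\big(\epsilon^{-2}Q_{j-1}+\epsilon Q_j+\epsilon^2Q_{j+1}\big)\quad(1\le j\le k-1).
\]
Downward induction, with $\epsilon$ small at each step, yields $Q_j\le CQ_{j-1}$ for $1\le j\le k$. Thus
\begin{equation}\label{inter}
\|u_j\|_{(r)}\le C(R-r)^{-2j}\|u\|_{(R)}\qquad(0\le j\le k,\ 0<r<R).
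\end{equation}
The same estimate holds for $v$.

\medskip
\noindent{\bf Step 2: Decay of averages.} Let $1\le r<R\le2$ and $\delta=R-r$. We claim that
\begin{equation}\label{reverse}
\|u\|_{(r)}\le C\delta^{-N}\|u\|_{L^p(B_R)} .
\end{equation}
For $p\ge1$ this is H\"older's inequality, so let $p<1$. Take a cut-off $\eta$ for $(r,(r+R)/2)$. By \eqref{comm} and \eqref{inter},
\[
\|P_\tau\Delta(\eta u)\|_{L^1}\le C\tau^{-1/2}\delta^{-2}\|u\|_{(R)}\qquad(0<\tau\le1).
\]
Let $\chi=2n/(2n-1)$. By (a) and (b), for $\tau\le1$ the operator $P_\tau$ maps $L^1(M)$ to $L^\chi(B_2)$ with norm at most $C\tau^{-1/4}$. Writing $P_\tau=P_{\tau/2}P_{\tau/2}$ in \eqref{duhamel}, with $T=1$, we get $\|u\|_{L^\chi(B_r)}\le C\delta^{-2}\|u\|_{(R)}$. Interpolation of $L^1$ between $L^p$ and $L^\chi$, followed by Young's inequality, gives
\[
\|u\|_{(r)}\le\tfrac12\|u\|_{(R)}+C\delta^{-N}\|u\|_{L^p(B_R)} .
\]
The iteration lemma now proves \eqref{reverse}.

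Since $u^p=(-\Delta)^kv$, estimate \eqref{reverse} and estimate \eqref{inter} for $v$, used with an intermediate radius, give $\|u\|_{(r)}\le C\delta^{-N}\|v\|_{(R)}^{1/p}$. In the same way, $\|v\|_{(r)}\le C\delta^{-N}\|u\|_{(R)}^{1/q}$. As $pq>1$, it follows, with larger values of $N$, that
\[
\|u\|_{(r)}\le C\delta^{-N}\|u\|_{(R)}^{1/(pq)}\le\tfrac12\|u\|_{(R)}+C\delta^{-N}.
\]
Hence $\|u\|_{(1)}\le C$. By rescaling and \eqref{inter},
\begin{equation}\label{decay}
\frac1{|B_R|}\int_{B_R}|u_j|\le CR^{-a-2j}\qquad(0\le j\le k,\ R>0).
\end{equation}

\medskip
\noindent{\bf Step 3: The representation.} Suppose that $u_{j+1}>0$, which is true for $j=k-1$. Apply \eqref{duhamel} to $z=u_j$ with a cut-off for $(R,2R)$, and let $R\to\infty$. At each fixed point, the terms containing derivatives of $\eta$ tend to zero by (b) and \eqref{decay}. Therefore
\[
u_j=P_Tu_j+\int_0^TP_\tau u_{j+1}\,d\tau .
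\]
Again by (b) and \eqref{decay}, $P_Tu_j\to0$ pointwise as $T\to\infty$. So $u_j=I_2u_{j+1}>0$. By induction and the semigroup property, $u=I_{2k}(v^q)$. Likewise $v=I_{2k}(u^p)$.
\end{proof}

The non-existence and rigidity statements in Corollary \ref{corollary2} follow from Lemma \ref{lemma6} and Theorems \ref{theorem2} and \ref{theorem3}. The existence statement holds with $M=\R^n$, by \cite[Corollary 2]{V} with zero weights. This also proves Corollary \ref{corollary1} when $pq>1$.

Finally, when $k=1$, the maximum principle on an exhaustion of $M$ shows that every solution satisfies $u\ge I_2(v^q)$ and $v\ge I_2(u^p)$. Lemma \ref{lemma5} then excludes $pq\le1$, and both corollaries are proved. \qed

\end{document}
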